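\documentclass{amsart}
\usepackage{amssymb,mathrsfs}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}\def\E{\mathbb E}
\def\N{\mathrm N}\def\sF{\mathscr F}\def\sA{\mathscr A}\def\sD{\mathscr D}
\def\cH{\mathcal H}\def\cG{\mathcal G}\def\cM{\mathcal M}\def\cZ{\mathcal Z}
\def\one{\mathbf 1}\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\def\ov{\overline}\def\half{\tfrac12}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\tr}{Tr}\DeclareMathOperator{\cond}{cond}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Non-vanishing for the full cubic family]{Unconditional non-vanishing for the full family of cubic $L$-functions over the Eisenstein field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that $L(\frac12,\psi)\ne0$ for more than $13.6\%$ of all cubic Hecke characters $\psi$ of the Eisenstein field, ordered by conductor. For this family a positive proportion was known only under GRH. For the thin subfamily of residue symbols with square-free modulus we obtain the proportion $4/17$, compared with $1/7$ known unconditionally and $2/13$ known under GRH. The main ingredient is a mean value estimate for a cubic $L$-function multiplied by an arbitrary Dirichlet polynomial. Its proof uses Poisson summation and positivity, and requires neither metaplectic forms nor the cubic large sieve.
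\end{abstract}

\maketitle

\section{Introduction}

Let $\sF$ be a family of primitive characters of a fixed order, arranged by conductor. The conjectures of Katz and Sarnak \cite{KS} predict, for the natural families over $\Q$ and $\Q(\omega)$, that $L(\frac12,\chi)\neq0$ for almost all $\chi\in\sF$. A positive proportion can be sought through the one-level density, which requires GRH, or through mollified moments. For quadratic characters these methods give $15/16$ (\"Ozl\"uk and Snyder \cite{OS}) and $7/8$ (Soundararajan \cite{Sound}) respectively.

This paper concerns the cubic characters of $K=\Q(\omega)$, $\omega=e^{2\pi i/3}$. Up to a factor at $3$, they are the residue symbols $\chi_{ab^2}$ with $ab$ square-free, and the conductor is $ab$. Most of the literature treats the thin family $b=1$. Luo \cite{Luo} found infinitely many non-zero central values in it. Assuming GRH, David and G\"ulo\u{g}lu \cite{DG} computed its one-level density for support in $(-\frac{13}{11},\frac{13}{11})$ and deduced the proportion $2/13$. David, de Faveri, Dunn and Stucky \cite{DDDS} then obtained $1/7$ unconditionally, with a mollifier of length $X^{1/6}$. Diaconu, Ion, Pa\c{s}ol and Popa \cite{DIPP} treated characters of every order. They also allowed $b\ne1$, but ordered the characters by $\N(ab^2)$, which keeps $b$ essentially bounded.

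There are $\asymp X\log X$ cubic characters with conductor of norm at most $X$, and the thin family has density zero among them. The non-vanishing problem for the full family was raised in \cite{DG}. Under GRH, G\"ulo\u{g}lu and Yesilyurt \cite{GY} obtained a proportion of about $\exp(-e^{101})$. Unconditionally, G\"ulo\u{g}lu \cite{Gu} obtained a set of density zero, and de Faveri \cite{dF} recently proved the bound $O(X^{1+\eps})$ for the second moment. We give an unconditional positive proportion.

\subsection{Statement of the results}
Let $\lambda=1-\omega$, and call $n\in\Z[\omega]$ \emph{primary} if $n\equiv1\bmod 3$. For primary $n$ put $\chi_n(v)=(\frac vn)_3$. For $v\neq0$ let $\psi_v$ be the primitive Hecke character inducing $(n)\mapsto\chi_n(v)$. By Kummer theory, each cubic character of $K$ is $\psi_v$ for exactly one
\[
v=\xi ab^2\ne1,\qquad \xi\in\{\omega^i\lambda^j:0\le i,j\le2\},\quad a,b\text{ primary},\quad ab\text{ square-free}.
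\]
Let $\sF(\xi,\nu)$ consist of those with a given $\xi$ and with $ab^2\equiv\nu\bmod 9$. The full family $\sF_3$ of \cite{DG} is $\sF(1,1)$, and the thin family $\sF_3'$ is its part with $b=1$.

\begin{thm}\label{full}
Let $\sF$ be the family of all cubic Hecke characters of $K$, or any one of the families $\sF(\xi,\nu)$. Then
\[
\liminf_{X\to\infty}\frac{\#\{\psi\in\sF:\N(\cond\psi)\le X,\ L(\half,\psi)\ne0\}}{\#\{\psi\in\sF:\N(\cond\psi)\le X\}}\ge\frac{16}{17}-3\log\frac{17}{13}=0.1363\ldots
\]
\end{thm}

Since $\zeta_K(\frac12)\ne0$, it follows that more than $13.6\%$ of the cyclic cubic extensions of $K$, ordered by discriminant, have Dedekind zeta function non-zero at $\frac12$.

\begin{thm}\label{thin}
For the family $\sF_3'$, the same lower limit is at least $4/17=0.2352\ldots$
\end{thm}

Both results follow from an evaluation of mollified moments in which $b$ may be almost as large as $a$. Write $\sum^B$ for a sum over the $\psi_v\in\sF(\xi,\nu)$ with $B\le\N b<2B$. The number $c_\lambda=(1-\psi_v(\lambda)/\sqrt3)^{-1}$ depends only on $(\xi,\nu)$.

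\begin{thm}\label{moments}
Fix $0\le\beta<\frac12$ and $0<\theta<\min\{\frac4{13},\frac{1-2\beta}3\}$. Fix $W\in C_c^\infty(0,\infty)$, and a real $F\in C_c^\infty(\R)$ which vanishes on $[\theta,\infty)$ and has $|F|\le1$. Let
\begin{equation}\label{moll}
P(v)=\sum_{l\ \mathrm{primary}}\mu(l)F\Bigl(\frac{\log\N l}{\log X}\Bigr)\frac{\chi_l(v)}{\sqrt{\N l}}
\end{equation}
and $\sA=\sum^BW(\N(ab)/X)$. Then, uniformly for $1\le B\le X^\beta$,
\begin{align*}
\sum\nolimits^BW\Bigl(\frac{\N(ab)}X\Bigr)L(\half,\psi_v)P(v)&=c_\lambda F(0)\,\sA+o(X),\\
\sum\nolimits^BW\Bigl(\frac{\N(ab)}X\Bigr)|L(\half,\psi_v)P(v)|^2&=|c_\lambda|^2\Bigl(F(0)^2+\int_0^\infty F'(u)^2du\Bigr)\sA+o(X).
\end{align*}
\end{thm}

By a \emph{polynomial of length $T$} we mean $P(v)=\sum_{\N l\le T}\alpha_l\chi_l(v)\N l^{-1/2}$, summed over primary square-free $l$, with $|\alpha_l|\le1$. The main ingredient in Theorem \ref{moments} is the following estimate.

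\begin{thm}\label{mean}
For every $\eps>0$ there is $C$ such that, for $A,B,T\ge1$, $t\in\R$ and every polynomial $P$ of length $T$,
\begin{equation}\label{meaneq}
\sum_{\substack{u\in\Z[\omega]\\0<\N u\le A}}\ \sum_{\substack{b\ \mathrm{primary}\\\N b\le B}}|L(\half+it,\psi_{ub^2})P(ub^2)|^2\le C(1+|t|)^C(ABT)^\eps\bigl(AB+(AB^2)^{2/3}T\bigr).
\end{equation}
\end{thm}

The case $T=1$, $t=0$ recovers de Faveri's second moment bound over $K$. In general \eqref{meaneq} has the strength of the Lindel\"of hypothesis for $T\le(A/B)^{1/3}$.

We describe the method and its sources. Poisson summation in $a$ produces sums of Gauss sums depending on a dual variable $k$. As de Faveri \cite{dF} observed, $k$ and $b$ can then be merged; our treatment of square factors is also close to his. We lengthen the dual sum by multiplying its variable by cubes, and apply Poisson summation again to return to $L$-functions of smaller conductor. Such enlargement arguments go back to Heath-Brown \cite{HB95,HB00}. The use of perfect powers follows X.~Li \cite{Li}, and a related recursion for sextic characters appears in \cite{OAI}. To keep both sides of the Poisson formula positive we use a self-dual weight, similar to the correction factors of multiple Dirichlet series \cite{Di}.

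The obstacle is the bias of cubic Gauss sums, which is responsible for a term of order $X^{5/6}$ in the second moment \cite{Di,dF} and which the enlargement would magnify. We remove it by applying a differential operator to the test function. An uncertainty principle shows that this can be done while keeping the weight of every character essentially non-negative.

The method gives no non-vanishing when $\N a$ and $\N b$ have the same size. Such pairs have density zero here. However, the base changes of cubic Dirichlet characters over $\Q$ have $b=\ov a$, and we do not obtain a positive proportion for that family.

\subsection{Structure of the paper}
Section \ref{prelim} contains the facts we need about $L$-functions and Gauss sums. In Section \ref{poisson} we apply Poisson summation to the family, assuming a bound for the dual sums (Proposition \ref{dual}). Section \ref{pfmom} deduces Theorem \ref{moments} from Theorem \ref{mean}, which is proved in Section \ref{pfmean}. Proposition \ref{dual} is proved in Section \ref{pfdual}, and Theorems \ref{full} and \ref{thin} in Section \ref{nonvan}.

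The summation variables $a,b,d,f,l,m,n,q,r$ are primary, $p$ is a primary prime, and $k,v$ are arbitrary elements of $\Z[\omega]$. In each argument all lengths and moduli are bounded by a fixed power of a parameter $Z$, and $x\lesssim y$ means $x\ll_\eps Z^\eps y$ for every $\eps>0$. The implied constant may depend polynomially on $t$ and on bounds for finitely many derivatives of the test functions. The degree and the number of derivatives may depend on $\eps$. We write $\widetilde V(s)=\int_0^\infty V(y)y^{s-1}dy$ and $\vartheta_y=y\,\partial/\partial y$.

\section{Cubic $L$-functions and cubic Gauss sums}\label{prelim}

\subsection{Cubic Hecke $L$-functions}
We use the following standard facts \cite[Ch.~9]{IR}, \cite[Ch.~5]{IK}. We have $\chi_m(n)=\chi_n(m)$ and $\chi_n(-1)=1$. The nine functions $n\mapsto\chi_n(\xi)$ are the characters of the group of primary classes modulo $9$. The character $\psi_v$ is trivial exactly when $v$ is a cube, and $1/L(1+it,\psi_v)\lesssim1$. If $v=\xi ab^2$ with $ab$ square-free, then $\psi_v$ has conductor $\mathfrak fab$ with $\mathfrak f\mid9$, and
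\[
L(s,\psi_v)=(1-\psi_v(\lambda)3^{-s})^{-1}\sum_m\chi_m(v)\N m^{-s}.
\]
Here $\mathfrak f$ and $\psi_v(\lambda)$ depend only on $(\xi,\nu)$, because elements congruent to $1$ modulo $9$ are $\lambda$-adic cubes. The function $\Lambda(s,\psi)=(3\N(\cond\psi))^{s/2}(2\pi)^{-s}\Gamma(s)L(s,\psi)$ equals $\Lambda(1-s,\ov\psi)$ times a constant of modulus one.

Fix $(\xi,\nu)$, put $z_+=\psi_v(\lambda)$ and $z_-=\ov{z_+}$, and define
\begin{gather*}
\gamma_t(s)=\Bigl(\frac{3\N\mathfrak f}{4\pi^2}\Bigr)^s\prod_\pm\frac{\Gamma(\frac12+s\pm it)}{\Gamma(\frac12\pm it)}\bigl(1-z_\pm3^{-1/2-s\mp it}\bigr)^{-1},\\
U_t(y)=\frac1{\pi i}\int_{(2)}\gamma_t(s)\bigl((\half+s)^2+t^2\bigr)e^{s^2}y^{-s}\frac{ds}s,\qquad U_t^\sharp=\bigl((\vartheta_y+\half)^2+t^2\bigr)U_t .
\end{gather*}

\begin{lem}\label{afe}
For $v=\xi ab^2$ with $ab$ square-free and $ab^2\equiv\nu\bmod9$, and for $t\in\R$,
\[
(\tfrac14+t^2)^2|L(\half+it,\psi_v)|^2=\sum_{m_1,m_2}\frac{\chi_{m_1}\ov\chi_{m_2}(v)}{\sqrt{\N(m_1m_2)}}\Bigl(\frac{\N m_2}{\N m_1}\Bigr)^{it}U_t^\sharp\Bigl(\frac{\N(m_1m_2)}{\N(ab)}\Bigr).
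\]
\end{lem}
\begin{proof}
The function $\Lambda(\frac12+it+s,\psi_v)\Lambda(\frac12-it+s,\ov\psi_v)e^{s^2}\prod_\pm((\frac12\pm s)^2+t^2)$ is even and entire. Its value at $0$ is therefore its integral against $ds/\pi is$ on $\re s=2$.
\end{proof}

\subsection{Gauss sums and Poisson summation}
Let $\check e(z)=\exp(2\pi i\tr(z/\sqrt{-3}))$. For a function $\varphi$ on $\Z[\omega]/Q$ put $\widehat\varphi(k)=\N Q^{-1/2}\sum_{v\bmod Q}\varphi(v)\check e(kv/Q)$. With $c_0=2\pi/\sqrt3$, the Poisson formula reads
\begin{equation}\label{pois}
\sum_v\varphi(v)W(\N v)=\frac1{\sqrt{\N Q}}\sum_k\widehat\varphi(k)\check W\Bigl(\frac{\N k}{\N Q}\Bigr),\quad \check W(y)=c_0\int_0^\infty W(x)J_0(2c_0\sqrt{xy})dx.
\end{equation}
If $\varphi_1,\varphi_2$ have coprime moduli $Q_1,Q_2$, then
\begin{equation}\label{crt}
\widehat{\varphi_1\varphi_2}(k)=\widehat\varphi_1(kQ_2^{-1})\,\widehat\varphi_2(kQ_1^{-1}).
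\end{equation}
For square-free $n$, the Gauss sum $g(n)=\widehat\chi_n(1)$ has modulus one, and $\widehat\chi_n=g(n)\ov\chi_n$. If $mn$ is square-free, then $g(mn)=g(m)g(n)\ov\chi_m(n)$.

For square-free $n_1,n_2$ with greatest common divisor $d$, define
\[
h(v;n_1,n_2)=\chi_{n_1/d}(v)\ov\chi_{n_2/d}(v)\prod_{p\mid d}h_p(v),\qquad h_p(v)=\one_{p\nmid v}+\N p\,\one_{p^2\mid v}.
\]
This agrees with $\chi_{n_1}\ov\chi_{n_2}(v)$ when $v$ is square-free.

\begin{lem}\label{selfdual}
With respect to the modulus $n_1n_2$, we have
$\widehat h(k;n_1,n_2)=g(n_1)\ov{g(n_2)}\,\ov{h(k;n_1,n_2)}$.
\end{lem}
\begin{proof}
The Ramanujan sum modulo $p^2$ equals $0$, $-\N p$ or $\N p^2-\N p$ according as $p\nmid k$, $p\,\|\,k$ or $p^2\mid k$. Hence $\widehat h_p=h_p$ modulo $p^2$. With $n_i=dn_i'$, \eqref{crt} gives
\[
\widehat h(k;n_1,n_2)=g(n_1')\chi_{n_1'}(d^2n_2')\,\ov{g(n_2')\chi_{n_2'}(d^2n_1')}\ \ov{h(k;n_1,n_2)}.
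\]
Now use cubic reciprocity and $g(n_i)=g(d)g(n_i')\chi_{n_i'}(d^2)$.
\end{proof}

For finite sequences $c,c'$ supported on square-free elements, put $\langle c,c'\rangle_v=\sum c_{n_1}\ov{c'_{n_2}}\,h(v;n_1,n_2)$. This form is positive semi-definite, since
\begin{equation}\label{norm}
\|c\|_v^2:=\langle c,c\rangle_v=\sum_{f^2\mid v}\N f\,\Bigl|\sum_nc_{fn}\chi_n(v)\Bigr|^2.
\end{equation}
Put $c_n^*=\ov{c_ng(n)}$. By Lemma \ref{selfdual},
\begin{equation}\label{dualform}
\sum_{n_1,n_2}c_{n_1}\ov{c'_{n_2}}\,\widehat h(k;n_1,n_2)=\ov{\langle c^*,c'^*\rangle_k}.
\end{equation}

\begin{lem}\label{mono}
For $u\in\Z[\omega]$ we have $\|(c_n\chi_n(u))_n\|_v\le\|c\|_{uv}$. For primary $r$ we have $\|c\|_v^2\lesssim\|c\|_{vr^3}^2$.
\end{lem}
\begin{proof}
The first claim is immediate from \eqref{norm}. The matrix $h(v;\cdot,\cdot)$ is the tensor product over $p$ of the positive semi-definite matrices $\left(\begin{smallmatrix}1&\ov\chi_p(v)\\\chi_p(v)&h_p(v)\end{smallmatrix}\right)$, each of which is at most $2\operatorname{diag}(1,\N p)$. Passing from $v$ to $vr^3$ replaces the factor at each $p\mid r$ by $\operatorname{diag}(1,\N p)$ and leaves the others unchanged.
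\end{proof}

\subsection{From sequences to $L$-functions}
A \emph{sequence of shape $(M,T)$} is one of the form
\begin{equation}\label{shape}
c_n=\frac{\mu^2(n)\one_{(n,q)=1}}{\sqrt{\N n}}\sum_{ml=n}\alpha_lV\Bigl(\frac{\N m}M\Bigr),
\end{equation}
where $V$ is smooth and supported in $[\frac14,4]$, $|\alpha_l|\le1$, and $\alpha_l=0$ for $\N l>T$. It vanishes unless $M\ge\frac14$ and $T\ge1$.

\begin{lem}\label{major}
Let $c$ be as in \eqref{shape} and let $f\mid v\neq0$. Suppose that $v$ is not a cube, or that $\widetilde V(\frac12)=0$. Then
\[
\N f\,\Bigl|\sum_nc_{fn}\chi_n(v)\Bigr|^2\lesssim\sum_{f'\mid f}\ \sum_{\N r\le T}\frac1{\N r}\int_\R|L(\half+it,\psi_v)P_{f'r}(v)|^2|\widetilde V(it)|\,dt,
\]
where $P_d(v)=\sum_{(l,q)=1}\mu^2(dl)\alpha_{dl}\chi_l(v)\N l^{-1/2}$ has length $T/\N d$.
\end{lem}
\begin{proof}
We may assume that $f$ is square-free and coprime to $q$. The factor $\chi_n(v)$ forces $(n,f)=1$, so $\sqrt{\N f}\sum_nc_{fn}\chi_n(v)$ equals
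\[
\sum_{f'f''=f}\sum_{(l,q)=1}\frac{\mu^2(l)\alpha_{f'l}\chi_l(v)}{\sqrt{\N l}}\sum_{(m,lq)=1}\frac{\mu^2(m)\chi_m(v)}{\sqrt{\N m}}V\Bigl(\frac{\N(f''m)}M\Bigr).
\]
Put $\ell_\pi(s)=(1+\psi_v(\pi)\N\pi^{-1/2-s})^{-1}$ for a prime $\pi$. Since $(l,3qv)=1$, the Dirichlet series of the $m$-sum is
\[
\frac{L(\frac12+s,\psi_v)}{L(1+2s,\ov\psi_v)}\prod_{\pi\mid3qv}\ell_\pi(s)\sum_{r\mid l}\prod_{p\mid r}(\ell_p(s)-1).
\]
By hypothesis we may apply Mellin inversion on $\re s=0$ without meeting a pole. There the last product is $\lesssim\N r^{-1/2}$, and the sum over $l\equiv0\bmod r$ has modulus at most $\N r^{-1/2}|P_{f'r}(v)|$. The lemma follows from Cauchy--Schwarz.
\end{proof}

We shall separate variables as follows. Fix a real smooth $V_0$, supported in $[\frac14,4]$ and equal to $1$ on $[\frac12,2]$. If $\Theta$ is smooth and supported in $[\frac12,2]^2$, Mellin inversion gives
\begin{equation}\label{sep}
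(\vartheta_{y_1}+\sigma)(\vartheta_{y_2}+\sigma)\Theta=\frac1{4\pi^2}\iint\widetilde\Theta(-it_1,-it_2)V_{\sigma,t_1}(y_1)V_{\sigma,t_2}(y_2)\,dt_1dt_2,
\end{equation}
where $V_{\sigma,t}=(\vartheta_y+\sigma)(V_0(y)y^{it})$ satisfies $\widetilde V_{\sigma,t}(\sigma)=0$.

\section{Averaging over the family}\label{poisson}

For $\kappa\ge0$, let $\cH(\kappa)$ be the assertion of Theorem \ref{mean} with an extra factor $(AB)^\kappa$ on the right of \eqref{meaneq}. Define the operator
\[
\sD=\prod_{i=1,2}(\vartheta_{y_i}+\half)(\vartheta_x+\vartheta_{y_i}+\tfrac56).
\]
Let $A,M_1,M_2\ge\frac12$ and $B,T\ge1$. For each $b$ let $\Psi_b(x,y_1,y_2)$ be smooth and supported on $x\in[A/2,2A]$, $y_i\in[M_i/2,2M_i]$, with its derivatives under $\vartheta_x,\vartheta_{y_1},\vartheta_{y_2}$ bounded uniformly in $b$. Let $P_1,P_2$ be polynomials of length $T$ with coefficients $\alpha^{(1)},\alpha^{(2)}$. Writing $v=\xi ab^2$, we study
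\[
S=\sum_{\substack{B\le\N b<2B\\ab^2\equiv\nu\bmod9}}\mu^2(ab)P_1(v)\ov{P_2(v)}\sum_{m_1,m_2}\frac{\chi_{m_1}\ov\chi_{m_2}(v)}{\sqrt{\N(m_1m_2)}}\,\sD\Psi_b(\N a,\N m_1,\N m_2).
\]
Its expected value is
\[
S_0=\sum_{B\le\N b<2B}\delta(b)\sum_{m_i,l_i}\frac{\alpha^{(1)}_{l_1}\ov{\alpha^{(2)}_{l_2}}\,\E_b(m_1l_1,m_2l_2)}{\sqrt{\N(m_1l_1m_2l_2)}}\int_0^\infty\sD\Psi_b(x,\N m_1,\N m_2)\,dx,
\]
where
\[
\delta(b)=\frac{c_0\mu^2(b)}{81}\prod_{p\nmid b}\Bigl(1-\frac1{\N p^2}\Bigr)\prod_{p\mid b}\Bigl(1-\frac1{\N p}\Bigr),
\]
and $\E_b(n_1,n_2)$ is $\prod_{p\mid n_1n_2}(1+1/\N p)^{-1}$ if $n_1n_2^2$ is a cube coprime to $b$, and $0$ otherwise. Comparison with an Euler product gives
\begin{equation}\label{cubes}
\sum_{\substack{\N n_1,\N n_2\le Z^{O(1)}\\n_1n_2^2\text{ a cube}}}\N(n_1n_2)^{-1/2}\lesssim1,
\end{equation}
so that $S_0\lesssim AB$. To state the error term, put
\begin{gather*}
\varrho=B/A,\qquad\Delta=\varrho^{1/3}T,\qquad x_1=\varrho M_2T,\qquad x_2=\varrho M_1T,\\
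\Gamma_1=\min\bigl\{x_1+x_1^{1/3}+\Delta(x_1/x_2)^{1/3},\ Tx_1+(x_1/T)^{1/3}\bigr\},
\end{gather*}
and define $\Gamma_2$ by exchanging $x_1$ and $x_2$. Note that $(AB^2)^{2/3}T=AB\Delta$.

\begin{prop}\label{main}
Assume $\cH(\kappa)$. For $E\ge1$,
\[
S-S_0\lesssim E^4A(M_1M_2)^{3\kappa/4}(\Gamma_1\Gamma_2)^{1/2}+\frac{AB}E+\Bigl(\frac{AB}E\Bigr)^\kappa AB(1+\Delta).
\]
If $\kappa=0$ and each $P_i$ is either $1$ or the mollifier \eqref{moll}, then $1+\Delta$ may be replaced by $\Delta$.
\end{prop}

The proof uses the following bound, which is established in Section \ref{pfdual}.

\begin{prop}\label{dual}
Assume $\cH(\kappa)$. Let $c$ have shape $(M,T)$, with $\alpha$ supported on $T/2<\N l\le T$ and with $\widetilde V(\frac13)=0$. Then
\[
G_c(R):=\sum_{0<\N k\le R}\|c^*\|_k^2\lesssim M^{3\kappa/2}\cG(R,M,T),
\]
where
\[
\cG(R,M,T)=\min\bigl\{R+(RM^2T^2)^{1/3}+(RMT^4)^{1/3},\ RT+(RM^2T)^{1/3}\bigr\}.
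\]
\end{prop}

Inspecting each monomial shows that, for $x,y,z\ge1$,
\begin{equation}\label{homog}
\cG(R/x,M/y,T/z)\le\max\{x^{-1},(xyz)^{-1/3}\}\,\cG(R,M,T).
\end{equation}

We begin the proof of Proposition \ref{main} by expanding $P_1$ and $P_2$. Let $q$ be the product of the primes whose square divides $m_1l_1$ or $m_2l_2$. Write $m_il_i=r_in_i$ with $r_i\mid q^\infty$ and with $n_i$ square-free and coprime to $q$. For square-free $a$,
\begin{equation}\label{extend}
\chi_{m_1l_1}\ov\chi_{m_2l_2}(v)=\chi_{m_1l_1}\ov\chi_{m_2l_2}(\xi b^2)\,\chi_{r_1}\ov\chi_{r_2}(a)\,h(a;n_1,n_2).
\end{equation}
We use the right side to define the summand for all $a$, keeping $b$ square-free. Then we insert $\mu^2(ab)=\sum_{d^2\mid ab}\mu(d)$ and write $S=S_1+S_2$, where $S_1$ contains the terms $\N d\le E$.

In both parts we fix $r_1,r_2$ and the way each $r_i$ is divided between $m_i$ and $l_i$. We have $\N(r_1r_2)^{-1/2}\le1/\N q$, and Rankin's trick gives
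\begin{equation}\label{rankin}
\sum_{\N r_1,\N r_2\le Z^{O(1)}}\frac1{\N q}\lesssim1.
\end{equation}

\subsection{Estimate of $S_2$}
Separate $y_1,y_2$ by \eqref{sep} with $\sigma=\frac12$; the transform decays rapidly, uniformly in $a$ and $b$. By \eqref{rankin} and Cauchy--Schwarz for $\langle\,,\rangle_a$, it suffices to bound the sum of $\|(c_n\chi_n(\xi b^2))_n\|_a^2$ over those $(a,b)$ for which $d^2\mid ab$ with some square-free $d$ of norm exceeding $E$. Here $c$ is as in \eqref{shape}, with $\widetilde V(\frac12)=0$. By \eqref{norm} and Lemma \ref{major}, we must therefore bound, for fixed $r$ and $t$,
\begin{equation}\label{tail}
\sum_{\N f\le T}\ \sum_{\substack{(a,b)\text{ as above}\\f^2\mid a,\ (f,b)=1}}|L(\half+it,\psi_v)P_{fr}(v)|^2 .
\end{equation}

Fix $f$. Let $d_1=(d,b)$, and let $d_2$ be the least common multiple of $d/d_1$ and $f$. Then $a=d_1d_2^2a'$ and $b=d_1b'$, so $v=\xi a'(b'd_2)^2d_1^3$. Fix $d_1$ and a dyadic range $\N d_2\asymp D$, where $D\gg\max\{\N f,E/\N d_1\}$. The cube $d_1^3$ only removes some coefficients of $P_{fr}$. The variables $\xi a'$ and $b'd_2$ have norms $\ll A/(D^2\N d_1)$ and $\ll BD/\N d_1$, and each pair of values arises $\lesssim1$ times. Thus $\cH(\kappa)$ bounds these terms by
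\begin{equation}\label{tail2}
\lesssim\Bigl(\frac{AB}E\Bigr)^\kappa\Bigl(\frac{AB}{D\,\N d_1^2}+\frac{AB\Delta}{\N f\,\N d_1^2}\Bigr).
\end{equation}
Using $D\gg\N f$ and summing over $D,d_1,f$, we get $S_2\lesssim(AB/E)^\kappa AB(1+\Delta)$.

For the last assertion of the proposition, write
\begin{equation}\label{fourier}
F\Bigl(\frac{\log\N l}{\log X}\Bigr)=\int_\R\N l^{-z}\phi(y)\,dy,\qquad z=\frac{1+iy}{\log X},
\end{equation}
where $\phi$ is the Schwartz function with $e^uF(u)=\int\phi(y)e^{-iyu}dy$. If $P_i$ is the mollifier and $f\mid v$, then
\[
|P_{fr}(v)|\le\int_\R\Bigl|\sum_{\N l\le T,\ (l,qr)=1}\mu(l)\chi_l(v)\N l^{-1/2-z}\Bigr|\,|\phi(y)|\,dy.
\]
The right side is independent of $f$. By the divisor bound it is then enough to take $f=1$ in \eqref{tail}, as it is when $P_i=1$. Using $D\gg E/\N d_1$ in \eqref{tail2} with $\kappa=0$ gives $S_2\lesssim AB/E+AB\Delta$.

\subsection{The zero frequency in $S_1$}
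We apply \eqref{pois} to the sum over $a$. The term $k=0$ is $c_0\int\sD\Psi_b\,dx$ times the mean over $a$ of \eqref{extend} multiplied by $\one_{d^2\mid ab}\one_{ab^2\equiv\nu}$. This mean is a product of local means. It vanishes unless $m_1l_1(m_2l_2)^2$ is a cube, and it is at most $\N(\gcd(d,bn_1))/\N d^2$ in modulus. Summing it against $\mu(d)$ over all $d$ imposes $p^2\nmid ab$ at every $p$, and gives $c_0^{-1}\delta(b)\E_b(m_1l_1,m_2l_2)$. The terms $\N d>E$ contribute $\lesssim1/E$. By \eqref{cubes}, the zero frequency differs from $S_0$ by $\lesssim AB/E$.

\subsection{The non-zero frequencies in $S_1$}
Split $l_i$ into ranges $T_i/2<\N l_i\le T_i\le T$, and put $R=\varrho M_1T_1M_2T_2$. Fix $d$. Every prime of $d$ divides $a$, so we may assume $(d,q)=1$. Fix also the parts of $m_i$ and $l_i$ dividing $d$, for which there are $\lesssim1$ choices. From now on let $n_i$ denote the part of $m_il_i$ coprime to $dq$. Let $M_i',T_i'$ be $M_i,T_i$ divided by the norms of the parts of $m_i,l_i$ that have been fixed.

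As a function of $a$, the arithmetic factor is $\varphi(a)h(a;n_1,n_2)$, where $\varphi$ is a product of local factors. The factor at $3$ is the indicator of a class modulo $9$. The factor at $p\mid d$ has modulus $p^2$, is invariant under multiplication by units modulo $p^2$, and has mean absolute value at most $1$. At $p\mid q$, with $p^{e_i}\|r_i$, the factor is $\chi_p^{e_1}\ov\chi_p^{e_2}$. When this is principal we write it as $1-\one_{p\mid a}$ and treat the two terms separately. Each $p\mid q$ thus falls under one line of the following table, in which the modulus is $p^\sigma$.
\[
\begin{array}{c|c|c|c|c}
\text{case}&\text{factor}&\sigma&w_p&(\tau_1,\tau_2)\\\hline
\mathrm I&\chi_p&1&\N p^{-1/2}&(1,0)\\
\mathrm I&\ov\chi_p&1&\N p^{-1/2}&(0,1)\\
\mathrm{II}&1&0&1&(0,0)\\
\mathrm{III}&-\one_{p\mid a}&1&\N p^{-1}&(2,2)
\end{array}
\]
Let $Q=9d^2\prod_{p\mid q}p^\sigma$, and apply \eqref{pois} modulo $Qn_1n_2$. By \eqref{crt} and Lemma \ref{selfdual}, the finite transform is $\widehat\varphi(k(n_1n_2)^{-1})\,\chi_{n_1}\ov\chi_{n_2}(Q)\,\widehat h(k;n_1,n_2)$. Expanding the dependence on $n_1n_2\bmod9$ in characters, we find that
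\[
\N Q^{-1/2}\,\widehat\varphi(k(n_1n_2)^{-1})\,\chi_{n_1}\ov\chi_{n_2}(\xi b^2Q)
\]
is a sum of nine terms $\gamma\,\ov\chi_{n_1}(u_1b)\chi_{n_2}(u_2b)$. Here $\gamma\ll\prod_{p\mid q}w_p$ is independent of $n_1,n_2$. The $u_i\in\Z[\omega]$ are independent of $n_1,n_2,k,b$, and $\N u_i\ll E\prod_{p\mid q}\N p^{\tau_i}$. For instance, in the first line $\widehat\varphi$ contributes $\chi_p(n_1n_2)$ and $Q$ contributes $\chi_{n_1}\ov\chi_{n_2}(p)$, with product $\ov\chi_{n_1}(p)$. In the last line only $Q$ contributes, and $\chi_{n_1}\ov\chi_{n_2}(p)=\ov\chi_{n_1}\chi_{n_2}(p^2)$.

We next separate the variables in the archimedean factor. Put $y_i=\N m_i/M_i$, $z=\N(l_1l_2)/T_1T_2$ and $Y=A\,\N k/(\N Q\,M_1'T_1'M_2'T_2')$. For a function $\Phi$ of three variables let
\[
\Theta[\Phi]=\frac{c_0}{\sqrt{y_1y_2z}}\int_0^\infty\Phi(Ax,M_1y_1,M_2y_2)J_0\Bigl(2c_0\sqrt{\frac{xY}{y_1y_2z}}\Bigr)dx .
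\]
The Bessel transform and the factor $\N(n_1n_2)^{-1/2}$ from \eqref{pois}, multiplied by the weights $\N(\cdot)^{-1/2}$ of the fixed parts, together equal $A(M_1T_1M_2T_2)^{-1/2}\Theta[\sD\Psi_b]$. Integration by parts in $x$ gives
\[
\Theta[(\vartheta_x+\vartheta_{y_i}+\tfrac56)\Phi]=(\vartheta_{y_i}+\tfrac13)\Theta[\Phi].
\]
This identity is the reason for introducing $\sD$. It shows that $\Theta[\sD\Psi_b]=(\vartheta_{y_1}+\frac13)(\vartheta_{y_2}+\frac13)\Theta_0$, where all derivatives of $\Theta_0$ in $y_1,y_2,z$ are $\ll_J(1+Y)^{-J}$ for $z\asymp1$, uniformly in $b$. We may therefore restrict to $Y\le Z^\eps$, separate $z$ by Mellin inversion after inserting a smooth cutoff, and apply \eqref{sep} with parameter $\frac13$.

We obtain sequences $c_i$ of shape $(M_i',T_i')$, independent of $k$ and $b$, to which Proposition \ref{dual} applies. By \eqref{dualform} and Lemma \ref{mono}, the sum over $n_1,n_2$ is at most $\|c_1^*\|_{ku_1b}\|c_2^*\|_{ku_2b}$. Put $s_i=e_1+e_2-\sigma-\tau_i$ at each $p\mid q$. Then $\N(ku_ib)\le R_i$ with $R_i\lesssim E^3R\prod_{p\mid q}\N p^{-s_i}$. By Cauchy--Schwarz in $(k,b)$ and the divisor bound, our terms contribute
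\begin{equation}\label{contrib}
\lesssim\frac{A\prod_{p\mid q}w_p}{(M_1T_1M_2T_2)^{1/2}}\,G_{c_1}(R_1)^{1/2}G_{c_2}(R_2)^{1/2}.
\end{equation}

We have $s_i\ge0$, because $e_1+e_2\ge2$ in case I and $e_1+e_2\ge3$ otherwise. By Proposition \ref{dual} and \eqref{homog},
\[
G_{c_i}(R_i)\lesssim E^3M_i^{3\kappa/2}\cG(R,M_i,T_i)\prod_{p\mid q}\N p^{-\iota_i},\qquad\iota_i=\min\Bigl\{s_i,\frac{s_i+e_i}3\Bigr\}.
\]
We claim that $w_p\N p^{-(\iota_1+\iota_2)/2}\le1/\N p$. This is clear in case III. In case II both $s_i$ are at least $3$. In case I, take the index $i$ with $\tau_i=0$, so that $s_i=e_1+e_2-1$. If $e_1+e_2=2$, the table shows that $e_i=2$. If $e_1+e_2=3$, then $e_i\ge1$. Otherwise $s_i\ge3$. In each event $\iota_i\ge1$, which proves the claim.

Summing \eqref{contrib} by \eqref{rankin}, and then over $d$, we get
\[
\lesssim E^4A(M_1M_2)^{3\kappa/4}\prod_{i=1,2}\Bigl(\frac{\cG(R,M_i,T_i)}{M_iT_i}\Bigr)^{1/2}.
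\]
The variable $T_1$ occurs with exponent at least $-\frac13$ in each monomial of the first fraction, and at least $\frac13$ in each monomial of the second. So the product increases with $T_1$, and likewise with $T_2$. For $T_1=T_2=T$ the fractions are $\Gamma_1$ and $\Gamma_2$. This proves Proposition \ref{main}. \qed

\section{Proof of Theorem \ref{moments}}\label{pfmom}

In this section we assume Theorem \ref{mean}, that is, $\cH(0)$. We take $Z=X$ and $T=X^\theta$.

\subsection{Finding the length of the mollifier}

\begin{lem}\label{cases}
If $A\ge B$, $\Delta\le1$ and $M_1M_2\le AB$, then
\[
\Gamma_1\Gamma_2\ll B^2\bigl(\Delta+T^{13/6}(AB)^{-2/3}\bigr).
\]
\end{lem}
\begin{proof}
By symmetry assume $M_1\ge M_2$. Then $x_1x_2\le B^2\Delta^3/T$, $x_1\le B$ and $\varrho M_1\ll B^2$. We bound $\Gamma_2$ by its first expression and consider the three terms in turn. The second expression for $\Gamma_1$ gives
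\[
x_2\Gamma_1\le Tx_1x_2+\Delta\varrho M_1M_2^{1/3}\ll B^2\Delta,
\]
and the first gives
\[
x_2^{1/3}\Gamma_1\le(x_1x_2)^{1/3}(x_1^{2/3}+1)+\Delta x_1^{1/3}\ll B^2\Delta.
\]
For the last term we combine the two. Since $\min\{x_1^{1/3},Tx_1\}\le T^{1/2}x_1^{2/3}$,
\[
\Gamma_1\le x_1+\Delta(x_1/x_2)^{1/3}+(x_1/T)^{1/3}+T^{1/2}x_1^{2/3}.
\]
After multiplication by $\Delta(x_2/x_1)^{1/3}$, the first three terms are $\ll B^2\Delta$. The fourth is
\[
\Delta T^{1/2}(x_1x_2)^{1/3}\le B^{2/3}\Delta^2T^{1/6}=B^2T^{13/6}(AB)^{-2/3}.\qedhere
\]
\end{proof}

Let $\eta>0$ be small in terms of $\theta$ and $\beta$. For $X^{1-\eta}\le X'\le X$ and $j=1,2$, let $\cM_j(W,X')$ be the $j$-th sum in Theorem \ref{moments}, with the weight $W(\N(ab)/X')$ and the same $P$ and $B$. We expand $\cM_2$ by Lemma \ref{afe} with $t=0$. For $\cM_1$ we use
\[
L(\half,\psi_v)=\sum_m\frac{\chi_m(v)}{\sqrt{\N m}}\,U^\sharp\Bigl(\frac{\N m}{X^\eta\N(ab)}\Bigr)+O(X^{-10}),
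\]
where
\[
U(y)=\frac1{\pi i}\int_{(2)}\frac{e^{s^2}y^{-s}}{1-z_+3^{-1/2-s}}\frac{ds}s,\qquad U^\sharp=(\vartheta_y+\half)U.
\]
This follows on moving the contour far to the left. Let $\cM_j^0(W,X')$ be the expected value of the expanded sum, formed in the same way as $S_0$ is formed from $S$.

Suppose first that $W=(\vartheta_x+\frac56)^2W_0$ with $W_0\in C_c^\infty(0,\infty)$. Then $\cM_2$ has the form $S$ with
\[
\Psi_b=16\,W_0(x\N b/X')\,U_0\bigl(y_1y_2/(x\N b)\bigr).
\]
Up to a negligible error, $\cM_1$ has this form with $P_2=1$ and
\[
\Psi_b=\bigl((\vartheta_x+\tfrac56)W_0\bigr)(x\N b/X')\,U\bigl(y_1/(X^\eta x\N b)\bigr)\,\upsilon(y_2),
\]
where $\upsilon$ is supported in $[\frac12,2]$ and $\upsilon(1)=\upsilon'(1)=0$, $\upsilon''(1)=1$.

Apply a smooth dyadic partition of unity to $\Psi_b$. We have $A\asymp X'/B$, and the pieces with $M_1M_2>X^{1+2\eta}$ are negligible. To the others apply Proposition \ref{main} with $E=X^{2\eta}$. The hypothesis on $\theta$ makes both $\Delta$ and $T^{13/6}X^{-2/3}$ smaller than a fixed negative power of $X$, and the hypotheses of Lemma \ref{cases} hold up to factors $X^{O(\eta)}$. For small $\eta$ we conclude that
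\begin{equation}\label{special}
\cM_j(W,X')-\cM_j^0(W,X')\lesssim X^{1-2\eta}.
\end{equation}

\subsection{General weights}
For arbitrary $W$, the function $W(x)-2^{11/6}W(2x)+2^{5/3}W(4x)$ has Mellin transform $\widetilde W(w)(1-2^{5/6-w})^2$. It is therefore of the special form just treated. Put $\epsilon_i=2^{5i/6}(\cM_j-\cM_j^0)(W,X/2^i)$ for $1\le2^i\le X^\eta$. By \eqref{special}, the second differences of $\epsilon_i$ are $\lesssim X^{1-\eta}$.

Theorem \ref{mean}, Cauchy--Schwarz and \eqref{cubes} give $\cM_j(W,X'),\cM_j^0(W,X')\lesssim X'$. Hence the last two $\epsilon_i$ are $\lesssim X^{1-\eta/6}$. Summing twice, we obtain
\[
\cM_j(W,X)-\cM_j^0(W,X)=\epsilon_0\lesssim X^{1-\eta/6}.
\]

\subsection{The main terms}
M\"obius inversion and lattice point counting give
\begin{equation}\label{count}
\sum_{\N a\le x,\ ab^2\equiv\nu\bmod9}\mu^2(ab)=\delta(b)x+O\bigl(x^{1/2}(x\N b)^\eps\bigr).
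\end{equation}
Thus $\sA=\sum_b\delta(b)\int W(x\N b/X)dx+o(X)$, with $B\le\N b<2B$. On the other hand $\cM_j^0=\sum_b\delta(b)\int W(x\N b/X)I_j\,dx$, where
\begin{align*}
I_1&=\frac1{2\pi i}\int_{(2)}\frac{(1-2s)e^{s^2}(X^\eta x\N b)^s}{1-z_+3^{-1/2-s}}\sum_{m,l}\frac{\alpha_l\E_b(ml,1)}{\N l^{1/2}\N m^{1/2+s}}\frac{ds}s,\\
I_2&=\frac1{\pi i}\int_{(2)}\gamma_0(s)(1-4s^2)^2e^{s^2}(x\N b)^s\cZ(s)\frac{ds}s,\\
\cZ(s)&=\sum_{m_i,l_i}\frac{\alpha_{l_1}\alpha_{l_2}\E_b(m_1l_1,m_2l_2)}{\N(l_1l_2)^{1/2}\N(m_1m_2)^{1/2+s}},
\end{align*}
and $\alpha_l=\mu(l)F(\log\N l/\log X)$. It remains to evaluate $I_j$ uniformly for $x\N b\asymp X$.

In $I_1$ we have $m=l^2n^3$, so the series converges absolutely on $\re s\ge-\frac1{10}$, uniformly in $X$ and $b$. Move the contour there. In the residue at $0$, dominated convergence lets us replace $\alpha_l$ by $F(0)\mu(l)$, and then only $ml=1$ survives. Hence $I_1=c_\lambda F(0)+o(1)$.

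For fixed $l_1,l_2$, the sum over $m_1,m_2$ in $\cZ(s)$ is an Euler product. On $\re s\ge-\frac1{10}$ its factor at $p\nmid bl_1l_2$ is $(1-\N p^{-1-2s})^{-1}(1+O(\N p^{-6/5}))$. The factor is $O(\N p^{-2/5})$ if $p$ divides exactly one $l_i$, and $O(1)$ in the remaining cases. So $\cZ(s)/\zeta_K(1+2s)$ is holomorphic and $\lesssim T^{1/5}$ in this half-plane. As $T<X^{1/3}$, we may replace the contour in $I_2$ by the circle $|s|=1/(2\log X)$, with error $o(1)$.

Now insert \eqref{fourier} for $l_1$ and $l_2$. Comparing Euler products gives, first for $\re s>0$ and then on the circle by continuation,
\[
\cZ(s)=\iint\frac{\zeta_K(1+2s)\zeta_K(1+z_1+z_2)}{\zeta_K(1+s+z_1)\zeta_K(1+s+z_2)}\,\Pi_b(s,z_1,z_2)\,\phi(y_1)\phi(y_2)\,dy_1dy_2 .
\]
Here $\Pi_b$ is an Euler product whose factors at $p\nmid b$ are $1+O(\N p^{-6/5})$ when all real parts are at least $-\frac1{10}$. At the primes dividing $3b$ its factors are the inverses of those of the zeta quotient. Every factor equals $1$ at the origin, because $\sum_{l\mid n}\mu(l)=\one_{n=1}$.

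Since $\sum_{p\mid b}\log\N p/\N p\ll\log\log X$, we have $\Pi_b=1+o(1)$ for $|y_i|\le\sqrt{\log X}$. Larger $y_i$ are negligible, as the coefficient of $\phi(y_1)\phi(y_2)$ is $\ll(\log X)^{O(1)}$. We replace each zeta function by its polar term and use
\[
2\operatorname*{Res}_{s=0}\frac{X^s(s+z_1)(s+z_2)}{2s^2(z_1+z_2)}=1+\frac{(1+iy_1)(1+iy_2)}{2+iy_1+iy_2}.
\]
Writing $(2+iy_1+iy_2)^{-1}=\int_0^\infty e^{-(2+iy_1+iy_2)u}du$, as in \cite{Poly}, and noting that $\gamma_0(0)=|c_\lambda|^2$, we get
\[
I_2=|c_\lambda|^2\Bigl(F(0)^2+\int_0^\infty F'(u)^2du\Bigr)+o(1).
\]
This proves Theorem \ref{moments}, subject to Theorem \ref{mean}. \qed

\section{Proof of Theorem \ref{mean}}\label{pfmean}

The convexity bound and $|P(v)|^2\ll T$ give $\cH(2)$. We shall show that, for $0<\kappa\le2$,
\begin{equation}\label{step}
\cH(\kappa)\ \Longrightarrow\ \cH(\kappa'),\qquad\kappa'=\kappa-\kappa^2/32 .
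\end{equation}
The iterates tend to $0$, so this proves the theorem.

\subsection{Reduction to square-free variables}
Write $ub^2=\xi a_1b_1^2w^3$ with $a_1b_1$ square-free and $w\in\Z[\omega]$. Then $\N(a_1b_1w)\le\N(ub)$, because $\lceil(i+2j)/3\rceil\le i+j$ for all $i,j\ge0$. Each element arises from $\lesssim1$ pairs $(u,b)$, and the cube only removes some coefficients of $P$. For fixed $w$, the pair $(a_1,b_1)$ lies in $\lesssim1$ dyadic boxes with $A_1B_1\le AB/\N w$ and $A_1B_1^2\le AB^2/\N w^3$. The sum over $w$ therefore costs only a logarithm, and it suffices to prove that
\begin{equation}\label{goal}
\sum_{\substack{A\le\N a<2A,\ B\le\N b<2B\\ab^2\equiv\nu\bmod9}}\mu^2(ab)|L(\half+it_0,\psi_v)P(v)|^2\lesssim(AB)^{1+\kappa'}(1+\Delta).
\end{equation}
Complex conjugation exchanges $a$ and $b$, so we may assume $A\ge B$. We take $Z=200ABT(1+|t_0|)$, which we may assume to be large.

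\subsection{An uncertainty principle}
For a finite order Hecke character $\psi$ of $K$, put
\[
J_j(\psi)=\int_\R t^{2j}e^{-(t-t_0)^2}(\tfrac14+t^2)^2|L(\half+it,\psi)|^2dt\qquad(j\ge0).
\]
In this section $J_0(\psi)$ always denotes this integral.

\begin{lem}\label{uncert}
If $\N(\cond\psi)\le Z^2$, then $|L(\frac12+it_0,\psi)|^2\ll J_0(\psi)\log Z+Z^{-2}$, and for $j\ge1$,
\[
J_0(\psi)\le2\Bigl(\frac{(10\log Z)^j}{j!}\Bigr)^2J_j(\psi)+O_j(Z^{-2}).
\]
\end{lem}
\begin{proof}
Let $\Xi(u)=\int(\frac14+t^2)L(\frac12+it,\psi)e^{-(t-t_0)^2/2+itu}dt$. The integrand is entire in $t$. Shifting to $\operatorname{Im}t=\pm\sigma$ and using the functional equation gives $\Xi^{(i)}(u)\ll_{i,\sigma}Z^{i+2}(Z^4e^{-|u|})^\sigma$ for every $\sigma\ge1$. Hence $\Xi$ and its derivatives are negligible for $|u|\ge\ell:=5\log Z$.

By Plancherel, $\|\Xi^{(j)}\|_2^2=2\pi J_j(\psi)$. The first claim follows from Fourier inversion at $t_0$ and Cauchy--Schwarz on $[-\ell,\ell]$. Taylor's formula at $-\ell$ and Young's inequality give $\|\Xi\|_2\le(2\ell)^j\|\Xi^{(j)}\|_2/j!+O_j(Z^{-2})$, which implies the second.
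\end{proof}

\subsection{A positive weight in the image of $\sD$}
Fix a small $\eps>0$. The bump function $\exp(-1/(1-u^2))$ is convex near $u=\pm1$, so its second derivative is bounded below by a constant multiple of the function itself. Dilating it, we obtain a smooth $\varphi\ge0$ supported on $|u|\le\eps\log Z$, with $\varphi\gg1$ on $[0,\log2]$ and
\[
\varphi''\ge-\tau^2\varphi,\qquad\tau\asymp\frac1{\eps\log Z}.
\]
For an integer $j\ge1$ define
\[
\Psi_b=\Bigl(\frac xA\Bigr)^{-5/6}\varphi\Bigl(\log\frac xA\Bigr)\int_\R t^{2j-2}e^{-(t-t_0)^2}\Bigl(\frac{y_2}{y_1}\Bigr)^{it}U_t\Bigl(\frac{y_1y_2}{x\N b}\Bigr)dt,
\]
and let $S$ be the corresponding sum with $P_1=P_2=P$. The operators $\vartheta_x+\vartheta_{y_i}$ annihilate functions of $y_1y_2/x$. Hence $\sD$ replaces $\varphi$ by $\varphi''+t^2\varphi$ and $U_t$ by $U_t^\sharp$. By Lemma \ref{afe},
\[
S=\sum_{\substack{B\le\N b<2B\\ab^2\equiv\nu\bmod9}}\mu^2(ab)|P(v)|^2\Bigl(\frac{\N a}A\Bigr)^{-5/6}\bigl(\varphi''J_{j-1}(\psi_v)+\varphi J_j(\psi_v)\bigr),
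\]
where $\varphi$ and $\varphi''$ are evaluated at $\log(\N a/A)$.

Since $\tau^2t^{2j-2}\le\frac12t^{2j}+(2\tau^2)^j$, the last bracket is at least
\[
\varphi\cdot\bigl(\half J_j(\psi_v)-(2\tau^2)^jJ_0(\psi_v)\bigr).
\]
As $\tau\log Z\ll1/\eps$, we can choose $j=j(\eps)$ with $j!^2\ge8(200\tau^2\log^2Z)^j$. By Lemma \ref{uncert} the bracket is then at least $\varphi\cdot((2\tau^2)^jJ_0(\psi_v)-O(Z^{-2}))$. Using the first part of that lemma, we conclude that the left side of \eqref{goal} is $\ll_\eps(\log Z)^{2j+1}(|S|+1)$.

\subsection{Completing the induction}
In the definition of $\Psi_b$, move the contour of $U_t$ to $\re s=\sigma$ and then the $t$-contour to $\operatorname{Im}t=\pm\sigma$. No pole is crossed, and we gain a factor $(x\N b/y_i^2)^\sigma$ for $i=1$ or $i=2$, as we choose. So after a dyadic partition of unity we need only consider pieces with $x=AZ^{O(\eps)}$ and $M_1,M_2\le Z^{O(\eps)}\sqrt{AB}$. Taking $\re s=1/\log Z$ shows that their derivatives are $\lesssim1$.

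Up to factors $Z^{O(\eps)}$ we then have $x_i\le B\varrho^{1/2}T\le B\Delta$. The first expressions for $\Gamma_1$ and $\Gamma_2$ give
\[
\Gamma_1\Gamma_2\ll(1+B\Delta)^2+\Delta(1+B\Delta)+\Delta^2\ll B^2(1+\Delta)^2 .
\]
Now $S_0\lesssim AB$ and Proposition \ref{main} yield
\[
S\lesssim Z^{O(\eps)}\Bigl(1+E^4(AB)^{3\kappa/4}+(AB/E)^\kappa\Bigr)AB(1+\Delta).
\]
Choose $E=(AB)^{\kappa/32}$. As $7\kappa/8\le\kappa'$ and $\eps$ is arbitrary, this gives \eqref{goal}, and hence \eqref{step}. \qed

\section{Estimate of $G_c(R)$}\label{pfdual}

Here we prove Proposition \ref{dual}, using only $\cH(\kappa)$ and Section \ref{prelim}. We may assume $R\ge1$.

\subsection{The first bound}
Put $R'=\max\{R,MT,M^{1/2}T^2\}$. Average the inequality $\|c^*\|_k^2\lesssim\|c^*\|^2_{kr^3}$ of Lemma \ref{mono} over $\N r\le(R'/R)^{1/3}$. With the divisor bound, this gives $G_c(R)\lesssim(R/R')^{1/3}G_c(R')$. The first bound of the proposition will therefore follow from
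\begin{equation}\label{long}
G_c(R')\lesssim M^{3\kappa/2}R'.
\end{equation}

Choose $W\ge\one_{[0,1]}$ such that $W(\N z)$ is a Schwartz function on $\C$ and $\check W$ has compact support. By \eqref{dualform} and \eqref{pois},
\[
G_c(R')\le\sum_kW\Bigl(\frac{\N k}{R'}\Bigr)\|c^*\|_k^2=R'\sum_v\sum_{n_1,n_2}\frac{c_{n_1}\ov{c_{n_2}}\,h(v;n_1,n_2)}{\sqrt{\N(n_1n_2)}}\check W\Bigl(\frac{R'\N v}{\N(n_1n_2)}\Bigr).
\]
Only $\N v\ll Y:=(MT)^2/R'$ occur, and $Y\le\min\{MT,M^{3/2}\}$. Since $h(0;n_1,n_2)=\N n_1\one_{n_1=n_2}$, the term $v=0$ is $\ll R'\sum|c_n|^2\lesssim R'$.

\emph{The non-cubes.} Separate the variables in $\check W$ by Mellin inversion on $\re w=1/\log Z$. Up to a bounded factor, $c_n(\N n/MT)^{w-1/2}$ is again a sequence $c'$ of shape $(M,T)$. Apply \eqref{norm} and Lemma \ref{major}. For each $f'$ write $v=uf'^2$, and use $\cH(\kappa)$ with $A\asymp Y/\N f'^2$, $B=\N f'$ and length $T/\N f'$. This gives
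\[
\sum_{\substack{\N v\ll Y\\v\text{ not a cube}}}\|c'\|_v^2\lesssim Y^\kappa\sum_{\N f'\le T}\frac{Y+Y^{2/3}T}{\N f'}\lesssim M^{3\kappa/2}MT.
\]
By Cauchy--Schwarz, these $v$ contribute $\lesssim M^{3\kappa/2}R'$.

\emph{The non-zero cubes.} Each is $u^3$ for three values of $u$. With $d=(n_1,n_2)$,
\[
h(u^3;n_1,n_2)=\prod_{p\mid n_1n_2/d^2}(1-\one_{p\mid u})\prod_{p\mid d}\bigl(1+(\N p-1)\one_{p\mid u}\bigr).
\]
The function $z\mapsto\check W(\N z^3)$ is smooth and compactly supported on $\C$. By Poisson summation, $\sum_{u\ne0}\check W(\N u^3/x^3)=C_Wx+O(1)$ uniformly for $x>0$. Expand the products and apply this to the multiples of each divisor of $n_1n_2$. The error terms contribute
\[
\lesssim\frac{R'}{MT}\sum_{n_1,n_2}|c_{n_1}c_{n_2}|\,\N d\lesssim R'.
\]
Let $\rho(n)=\prod_{p\mid n}(1-1/\N p)$, and let $\varpi$ be multiplicative with $1+\varpi(p)=(2-1/\N p)\rho(p)^{-2}$, so that $\varpi(f)\lesssim1$. The main terms give a constant multiple of
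\begin{equation}\label{polar}
R'^{2/3}\sum_f\varpi(f)\Bigl|\sum_{f\mid n}c_n\rho(n)\N n^{-1/6}\Bigr|^2 .
\end{equation}
Write $f=f'f''$, with $f'$ dividing the $l$-variable of \eqref{shape} and $f''$ dividing the $m$-variable. The sum over what remains of the latter is
\[
\sum_{(m,flq)=1}\frac{\mu^2(m)\rho(m)}{\N m^{2/3}}V\Bigl(\frac{\N(f''m)}M\Bigr)\lesssim\Bigl(\frac M{\N f''}\Bigr)^{-1/6}.
\]
Indeed, $\sum_{(m,flq)=1}\mu^2(m)\rho(m)\N m^{-s}$ is $\zeta_K(s)$ times a product that converges absolutely for $\re s>\frac12$, and the pole at $s=1$ is cancelled by $\widetilde V(\frac13)=0$. Summing trivially over $l$, the inner sum in \eqref{polar} is $\lesssim M^{-1/6}T^{1/3}\N f^{-1/2}$. Hence \eqref{polar} is $\lesssim(R'^2T^2/M)^{1/3}\ll R'$. This proves \eqref{long}.

\subsection{The second bound}
Let $c^{(f')}$ be the sequence of shape $(M,1)$ with the same $V$, with $\alpha_1=1$, and with $q$ replaced by $qf'$. Let $f^2\mid k$, split $f=f'f''$ as above, and put $k=f'^2k'$. The relation $\ov{g(ml)}=\ov{g(m)g(l)}\chi_m(l)$, whose right side vanishes when $(m,l)\ne1$, gives
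\[
\sqrt{\N f}\,\Bigl|\sum_nc^*_{fn}\chi_n(k)\Bigr|\le\sum_{f'f''=f}\ \sum_{\N l\le T/\N f'}\frac{\sqrt{\N f''}}{\sqrt{\N l}}\Bigl|\sum_m(c^{(f')})^*_{f''m}\chi_m(k'l)\Bigr|.
\]
Since $f''^2\mid k'$, \eqref{norm} and Cauchy--Schwarz give
\[
\|c^*\|_k^2\lesssim\sum_{f'^2k'=k}\ \sum_{\N l\le T/\N f'}\|(c^{(f')})^*\|_{k'l}^2 .
\]
Merge $k'$ and $l$, and apply the first bound with $T=1$:
\[
G_c(R)\lesssim\sum_{\N f'\le T}G_{c^{(f')}}\Bigl(\frac{RT}{\N f'^3}\Bigr)\lesssim M^{3\kappa/2}\bigl(RT+(RM^2T)^{1/3}\bigr).
\]
This proves Proposition \ref{dual}, and so completes the proofs of Theorems \ref{moments} and \ref{mean}. \qed

\section{The proportion of non-vanishing}\label{nonvan}

Take $0\le W\le\one_{(0,1]}$ with $\int W$ close to $1$. Take $F$ to be a smooth approximation on $[0,\infty)$ to $\max\{0,1-u/\theta\}$, so that $F(0)=1$ and $\int_0^\infty F'^2$ is close to $1/\theta$. By Cauchy--Schwarz,
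\[
\sum\nolimits^BW\,\one_{L(1/2,\psi_v)\ne0}\ \ge\ \frac{|\sum^BW\,L(\frac12,\psi_v)P(v)|^2}{\sum^BW\,|L(\frac12,\psi_v)P(v)|^2},
\]
where $W$ is evaluated at $\N(ab)/X$. Consider the characters of $\sF(\xi,\nu)$ with $\N(ab)\le X$ and $B\le\N b<2B$. By Theorem \ref{moments} and \eqref{count}, at least a proportion $\theta/(1+\theta)-o(1)$ of them have non-zero central value, uniformly for $B\le X^\beta$. Taking $B=1$ and letting $\theta\to\frac4{13}$ proves Theorem \ref{thin}.

For Theorem \ref{full}, let $B$ run over the powers of $2$ up to $X^{1/2-\eps}$. The function $\delta(b)$ has a positive mean value. So by \eqref{count} each block contains $(C+o(1))X$ characters as $B\to\infty$, with $C>0$ independent of $(\xi,\nu)$. Complex conjugation permutes the families $\sF(\xi,\nu)$, preserves non-vanishing and exchanges $a$ and $b$. Thus the same statements hold for the blocks with $\N a\ll X^{1/2-\eps}$. The two collections of blocks overlap in $O(X)$ characters and omit $O(\eps X\log X)$.

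Divide $[0,\frac12-\eps]$ into short intervals for $\log B/\log X$, and use one mollifier on each. Letting their lengths and $\eps$ tend to zero, we find that the lower density of non-vanishing in $\sF(\xi,\nu)$ is at least
\[
2\int_0^{1/2}\frac{\theta(\beta)}{1+\theta(\beta)}\,d\beta,\qquad\theta(\beta)=\min\Bigl\{\frac4{13},\frac{1-2\beta}3\Bigr\}.
\]
With $u=1-2\beta$, this equals
\[
\int_0^{12/13}\frac{u\,du}{3+u}+\frac1{13}\cdot\frac4{17}=\frac{16}{17}-3\log\frac{17}{13}.
\]
On $\sF(\xi,\nu)$ the norm of the conductor is a constant multiple of $\N(ab)$, and these finitely many families partition the cubic characters of $K$. Theorem \ref{full} follows. \qed

\begin{thebibliography}{99}

\bibitem{DDDS} David, C.; de Faveri, A.; Dunn, A.; Stucky, J. \emph{Non-vanishing for cubic Hecke $L$-functions}, arXiv:2410.03048.

\bibitem{DG} David, C.; G\"ulo\u{g}lu, A. M. \emph{One-level density and non-vanishing for cubic $L$-functions over the Eisenstein field}, arXiv:2102.02469.

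\bibitem{dF} de Faveri, A. \emph{Optimal large sieve for fixed order characters}, arXiv:2610.04045.

\bibitem{Di} Diaconu, A. \emph{Mean square values of Hecke $L$-series formed with $r$-th order characters}, Invent. Math. 157 (2004), 635--684.

\bibitem{DIPP} Diaconu, A.; Ion, B.; Pa\c{s}ol, V.; Popa, A. A. \emph{On the second moment and non-vanishing of central values of Hecke $L$-functions of $r$-th order characters}, arXiv:2607.27131.

\bibitem{Gu} G\"ulo\u{g}lu, A. M. \emph{Non-vanishing of cubic Dirichlet $L$-functions over the Eisenstein field}, Proc. Amer. Math. Soc. (2025).

\bibitem{GY} G\"ulo\u{g}lu, A. M.; Yesilyurt, H. \emph{Mollified moments of cubic Dirichlet $L$-functions over the Eisenstein field}, J. Math. Anal. Appl. (2024).

\bibitem{HB95} Heath-Brown, D. R. \emph{A mean value estimate for real character sums}, Acta Arith. 72 (1995), 235--275.

\bibitem{HB00} Heath-Brown, D. R. \emph{Kummer's conjecture for cubic Gauss sums}, Israel J. Math. 120 (2000), 97--124.

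\bibitem{IR} Ireland, K.; Rosen, M. \emph{A Classical Introduction to Modern Number Theory}, 2nd ed., Springer, 1990.

\bibitem{IK} Iwaniec, H.; Kowalski, E. \emph{Analytic Number Theory}, AMS Colloq. Publ. 53, 2004.

\bibitem{KS} Katz, N.; Sarnak, P. \emph{Zeroes of zeta functions and symmetry}, Bull. Amer. Math. Soc. 36 (1999), 1--26.

\bibitem{Li} Li, X. \emph{Moments of quadratic twists of modular $L$-functions}, Invent. Math. 237 (2024), 697--733.

\bibitem{Luo} Luo, W. \emph{On Hecke $L$-series associated with cubic characters}, Compos. Math. 140 (2004), 1191--1196.

\bibitem{OAI} OpenAI. \emph{The Quasi-Riemann Hypothesis}, preprints (2026), github.com/openai/math.

\bibitem{OS} \"Ozl\"uk, A. E.; Snyder, C. \emph{On the distribution of the nontrivial zeros of quadratic $L$-functions close to the real axis}, Acta Arith. 91 (1999), 209--228.

\bibitem{Poly} Polymath, D. H. J. \emph{Variants of the Selberg sieve, and bounded intervals containing many primes}, Res. Math. Sci. 1 (2014), Art. 12.

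\bibitem{Sound} Soundararajan, K. \emph{Nonvanishing of quadratic Dirichlet $L$-functions at $s=\frac12$}, Ann. of Math. 152 (2000), 447--488.

\end{thebibliography}

\end{document}
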